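# Finite-amplitude Tollmien–Schlichting waves of every wavelength in plane Poiseuille flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every period, and every sufficiently large Reynolds number $\nu^{-1}$, the Navier–Stokes equations in a pressure-driven channel with no-slip walls have a non-laminar travelling wave. The wave has amplitude of order $\nu^{1/3}$ and lies at distance of order $\nu^{1/6}$ from Poiseuille flow. Its critical layers are chains of cat's eyes with asymptotically constant vorticity. Thus Tollmien–Schlichting waves survive at finite amplitude arbitrarily far beyond the neutral curve, and Poiseuille flow is not globally attracting in any periodic channel at high Reynolds number.

## 1. Introduction

Fix $\alpha>0$, and let $L=2\pi/\alpha$ and $\Omega=(\mathbb R/L\mathbb Z)\times(-1,1)$. We consider

$$\partial_t\mathbf u+\mathbf u\cdot\nabla\mathbf u+\nabla P=\nu\Delta\mathbf u+2\nu\mathbf e_1,\qquad \nabla\cdot\mathbf u=0,\qquad \mathbf u|_{y=\pm1}=0, \tag{1}$$

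with $P$ periodic. The laminar solution is $\mathbf u_P=(1-y^2)\mathbf e_1$.

### 1.1 Previous results

**Linear theory.** Grenier, Guo and Nguyen [13] constructed growing Tollmien–Schlichting modes. For Poiseuille flow they occupy the band $\nu^{1/7}\lesssim\alpha\lesssim\nu^{1/11}$. Chen, Wu and Zhang [8] constructed the neutral modes at the ends of the corresponding band for boundary layers. Li, Wang and Zhang [15] did so for Poiseuille flow, with uniqueness and transversality. Walters and Bassom [21] rigorously enclosed the critical Reynolds number.

**Nonlinear waves.** The best existence result we know for (1) is the Hopf bifurcation theorem of [15]; see [6] for boundary layers. It gives waves for small $\alpha$, with $\nu$ in an unquantified neighbourhood of a neutral value. Whether these waves lie on the linearly stable side is known only numerically [5].

**Fixed period.** For fixed $\alpha$ and $\nu\to0$ one leaves the unstable band. Almog and Helffer [1] proved stability of the even modes outside the band. In the standard periodic channel, Chen, Ding, Lin and Zhang [7] proved linear stability for small $\nu$, and nonlinear stability for Sobolev perturbations of size $\ll\nu^{7/4}$. See [9] for two-dimensional thresholds.

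The classical question behind this work is whether a finite disturbance can sustain itself where infinitesimal ones decay [18]. Computations say yes [22, 11]. So does the formal theory of nonlinear critical layers of Benney and Bergeron [3], Davis [10], Haberman [14], and Smith and Bodonyi [20]. The scalings and the physical mechanism below come from that theory. To our knowledge, its waves had not been constructed as Navier–Stokes solutions. Related rigorous constructions concern inviscid cat's eyes [16] or flows driven by the boundary [12].

### 1.2 The new result

A bar denotes the mean in $x$. For $0<b<1$ let $V_b=\mathrm{p.v.}\,\frac{2}{y^2-b^2}$. By Lemma 1 there is a unique $b_*\in(0,1)$ for which the lowest Dirichlet eigenvalue of $-\partial_y^2+V_{b_*}$ on $(-1,1)$ equals $-\alpha^2$. Let $\phi$ be its eigenfunction with $\phi(b_*)=1$, and put $c_*=1-b_*^2$.

For a continuous periodic function $A(x)$ with $\bar A=0$, define

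$$N_A=\sqrt{-\min A},\qquad F_A(N)=\int_{N_A}^N\frac{t\,dt}{\overline{\sqrt{t^2+A}}},\qquad \ell[A]=\lim_{N\to\infty}\big(N-F_A(N)\big).$$

The limit exists because the integrand is $1+O(t^{-2})$. Define also

$$\zeta_A(x,Y)=\begin{cases}\operatorname{sgn}(Y)\,F_A\big(\sqrt{Y^2-A(x)}\big),& Y^2-A(x)>N_A^2,\\ 0,& Y^2-A(x)\le N_A^2\quad\text{(the cat's eye)}.\end{cases}$$

Let $\ell_0=\ell[\cos\alpha x]$, which does not depend on $\alpha$. Jensen's inequality gives

$$F_A(N)\le\overline{\sqrt{N^2+A}}-\overline{\sqrt{N_A^2+A}}\le N-\overline{\sqrt{N_A^2+A}},$$

so $\ell_0\ge2\sqrt2/\pi$. By scaling, $\ell[s\cos\alpha x]=\ell_0\sqrt s$ for $s>0$. Finally set

$$a_*=\left(\frac{128\,\ell_0^2\,c_*}{\alpha\, b_*\,\phi'(1)^4}\right)^{1/3},\qquad A_*=\frac{a_*}{b_*}\cos\alpha x,\qquad \ell_*=\ell[A_*]>0 .$$

**Theorem.** For every $\alpha>0$ there is $\nu_0>0$ such that, for every $0<\nu\le\nu_0$, problem (1) has a smooth travelling wave $\mathbf u^\nu(x-c^\nu t,y)$, where

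$$\mathbf u^\nu=\big(U^\nu(y)+\nu^{1/3}\varphi^\nu_y,\ -\nu^{1/3}\varphi^\nu_x\big),\qquad\overline{\varphi^\nu}=0 .$$

As $\nu\to0$:

1. $c^\nu\to c_*$, and $\varphi^\nu\to a_*\phi(y)\cos\alpha x$ in $H^{5/4}(\Omega)$, hence uniformly.
2. $\nu^{-1/6}(\mathbf u^\nu-\mathbf u_P)\to-4\ell_*\min(1-|y|,\,1-b_*)\,\mathbf e_1$ uniformly.
3. $\nu^{-1/6}\|\nabla(\mathbf u^\nu-\mathbf u_P)\|_{L^2}^2\to8L\ell_*c_*$.
4. For some $b^\nu\to b_*$, the vorticity $\omega^\nu=\partial_yu_1^\nu-\partial_xu_2^\nu$ satisfies
$$\nu^{-1/6}\big(\omega^\nu(x,b^\nu+\nu^{1/6}Y)-\overline{\omega^\nu}(b^\nu)\big)\rightharpoonup-2\zeta_{A_*}(x,Y)\quad\text{in }L^2_{\rm loc}.$$

**Corollary.** Fix any period $L$. For all small $\nu$ there is a smooth solution of (1) that starts within $O(\nu^{1/6})$ of $\mathbf u_P$ in $L^\infty$, and within $O(\nu^{1/12})$ in $H^1$, and does not converge to $\mathbf u_P$. Moreover, the number of $L$-periodic travelling waves with distinct speeds tends to infinity as $\nu\to0$.

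Indeed, a travelling wave keeps a constant distance from $\mathbf u_P$. For the second statement, apply the theorem to $\alpha,2\alpha,\dots,n\alpha$; the limiting speeds are distinct by Lemma 1. These waves also solve the three-dimensional problem.

We do not prove uniqueness or instability of the waves, or that they connect to the branch of [15]. The proof gives no explicit $\nu_0$.

### 1.3 Method

Given a stream function $\psi$, we solve the *linear* advection–diffusion equation for the vorticity, recover a new stream function, and apply Schauder's theorem. Three facts make this work.

- The limiting critical-layer vorticity $\zeta_A$ is odd in $Y$ for every shape $A$. The outer flow therefore sees only the linear potential $V_b$.
- The outer mode $\phi$ is a ground state, so no higher harmonic is resonant.
- The amplitude is selected by the exact identity $\int\psi_x\Delta\psi=0$. The critical layers and the wall layers contribute to it with opposite signs, and only their leading terms are needed.

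In particular, we never have to resolve the thin viscous layers along the separatrices.

**Notation.** Put $h=\nu^{1/6}$ and $\varepsilon=h^3$; $h$ is always small. Write $\tilde f=f-\bar f$ and $f=\sum_{k\in\alpha\mathbb Z}f_ke^{ikx}$. Call $f$ *symmetric* if $f(x+L/2,-y)=-f(x,y)$. The operator $\Delta^{-1}$ carries Dirichlet conditions. Implicit constants depend only on $\alpha$ and on fixed auxiliary choices. The symbol $O(h^\infty)$ means $O(h^n)$ for every $n$.

## 2. The outer problem

**Lemma 1.** The lowest Dirichlet eigenvalue $\lambda(b)$ of $-\partial_y^2+V_b$ is simple. Its eigenfunction $\phi_b$, normalized by $\phi_b(b)=1$, is even and positive in $(-1,1)$, satisfies $\phi_b'(1)<0$, and depends continuously on $b$ in $C[-1,1]$. The map $\lambda$ is an increasing homeomorphism of $(0,1)$ onto $(-\infty,0)$.

*Proof.* We have $V_b=Q_b'$, where $Q_b=b^{-1}\log\big|\frac{y-b}{y+b}\big|$. The operator is defined by the form $\int(f'^2-2Q_bff')$ on $H_0^1$. The second term is bounded by $C\|Q_b\|_2\|f\|_2^{1/2}\|f'\|_2^{3/2}$. Hence the Rayleigh quotient has a minimizer $f$, and $|f|$ is also a minimizer.

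As in [19], put $g=f'-Q_bf$. The eigenvalue equation becomes

$$f'=Q_bf+g,\qquad g'=-Q_bg-(Q_b^2+\lambda)f,$$

a linear system with integrable coefficients. A nontrivial solution thus has $g\ne0$ at each zero of $f$. Since $(e^{-\int Q_b}f)'=e^{-\int Q_b}g$, the function $f$ changes sign at each interior zero. Applying this to $|f|$ shows that minimizers have no interior zero. Simplicity, evenness and $\phi_b'(1)<0$ follow.

The map $b\mapsto Q_b\in L^2$ is continuous on $(0,1]$. So $\lambda$ is continuous there, and $\phi_b$ is continuous for $b<1$ by compactness and simplicity.

By scaling, $\lambda(b)=b^{-2}\Lambda(1/b)$, where $\Lambda(T)$ is the lowest eigenvalue of the form with $Q_1$ on $(-T,T)$. The function $\Lambda$ is strictly decreasing, because a minimizer extended by zero cannot minimize on a larger interval. Also $\Lambda(1)=0$, because $1-y^2$ is a positive eigenfunction with eigenvalue $0$. The last assertion follows. ∎

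Let $\mathcal H^s=D((-\Delta)^{s/2})$, $s\in\mathbb R$, be the Dirichlet scale. We use the standard embeddings

$$\mathcal H^{5/4}\subset H^{5/4}(\Omega)\subset C^{1/4}(\bar\Omega),\qquad \mathcal H^s\subset L^2_xC_y^{s-1/2}\quad(\tfrac12<s<1).$$

Elements of these spaces vanish on the walls. Let $X$ be the space of real symmetric $\varphi\in\mathcal H^{5/4}$ with $\bar\varphi=0$.

Put $\rho(y)=\big||y|-b\big|$. Subtracting the values of $g$ at $\pm b$ gives, uniformly for $b$ near $b_*$ and small $t>0$,

$$\Big|\int_{\rho>t}\frac{2g\,dy}{y^2-b^2}\Big|\lesssim\|g\|_{C^{1/8}},\qquad\Big|\langle V_b,g\rangle-\int_{\rho>t}\frac{2g\,dy}{y^2-b^2}\Big|\lesssim t^{1/8}\|g\|_{C^{1/8}}. \tag{2}$$

So $\varphi\mapsto V_b\varphi$ maps $C^{1/8}(\bar\Omega)$ to $\mathcal H^{-5/8}$, and is norm continuous in $b$. Therefore

$$K_b\varphi=\Delta^{-1}(V_b\varphi)\in\mathcal H^{11/8}$$

defines a compact operator on $X$, norm continuous in $b$.

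Since $-\alpha^2$ is the lowest eigenvalue at $b_*$, Fourier expansion shows that $\ker(I-K_{b_*})$ is spanned by

$$\Phi_1=\phi(y)\cos\alpha x,\qquad\Phi_2=\phi(y)\sin\alpha x .$$

Let $\pi_j(\varphi)=\int\varphi\Phi_j\big/\int\Phi_j^2$. Fix an even, nonnegative, nonzero $E\in C_c^\infty(-b_*/2,b_*/2)$, and put $E_1=E(y)\cos\alpha x$ and $E_2=E(y)\sin\alpha x$. Then

$$\int_\Omega\Phi_j\Delta E_j=\int_\Omega V_{b_*}\Phi_jE_j<0,\qquad\int_\Omega\Phi_i\Delta E_j=0\quad(i\ne j). \tag{3}$$

**Lemma 2.** For $b$ near $b_*$, the operator $S_b=I-K_b-E_1\pi_1-E_2\pi_2$ is invertible on $X$, and $S_{b_*}\Phi_1=-E_1$. If $a>0$ and $S_b\varphi=-aE_1$, then $\pi_1(\varphi)-a$ has the sign of $b-b_*$.

*Proof.* Suppose $S_{b_*}\varphi=0$. Apply $-\Delta$ and test with $\Phi_j$. By (3), $\pi_j(\varphi)=0$ for $j=1,2$. Thus $\varphi\in\ker(I-K_{b_*})$, and so $\varphi=0$. The Fredholm alternative and continuity give invertibility. The formula for $S_{b_*}\Phi_1$ is immediate.

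If $S_b\varphi=-aE_1$, apply $-\Delta$ and test with $\phi_b\cos\alpha x$:

$$(\lambda(b)+\alpha^2)\int\varphi\,\phi_b\cos\alpha x=(\pi_1(\varphi)-a)\int(-\Delta E_1)\,\phi_b\cos\alpha x .$$

Both integrals are positive for $b$ near $b_*$, since $\varphi/a\to\Phi_1$ as $b\to b_*$. Now use Lemma 1. ∎

**Choice of constants.** Let $M=2a_*\|\Phi_1\|_X+1$ and $d=(1-b_*)/5$. The operator $S_{b_*}^{-1}-I$ is compact. We can therefore choose a bounded operator $\mathcal Q$ on $X$, with range spanned by finitely many Dirichlet eigenfunctions, such that

$$\|I-(I+\mathcal Q)S_{b_*}\|\le\frac1{4M}. \tag{4}$$

In particular, $I+\mathcal Q$ is invertible. Then choose $0<\beta\le\min(d,b_*/4)$ so that, for $|b-b_*|\le\beta$, Lemma 2 holds and

$$\|I+\mathcal Q\|\,\|K_b-K_{b_*}\|\le\frac1{4M}. \tag{5}$$

## 3. The interior vorticity

Put $\|f\|_{\rm wall}^2=\sum_k\|f_k\|^2_{L^\infty(1-d,1)}$. Call $(\varphi,m,b)$ *admissible* if $\varphi\in X\cap C^2(\bar\Omega)$, $m\in C[-1,1]$ is odd, and

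$$\begin{gathered}\|\varphi\|_X\le M,\qquad\|m\|_\infty\le h^{1/4},\qquad|b-b_*|\le\beta,\\ \|\nabla\varphi\|_\infty\le h^{-3/4},\qquad\|\nabla^2\varphi\|_\infty\le h^{-13/4},\qquad\|\varphi_{xy}\|_{\rm wall}\le h^{-1/4}.\end{gathered} \tag{6}$$

All estimates in Sections 3 and 4 are uniform over admissible triples. To such a triple we associate

$$\psi=\bar\psi(y)+h^2\varphi,\qquad\bar\psi''=-2y+m,\qquad\bar\psi'(b)=\bar\psi(0)=0 .$$

The function $\psi$ is symmetric, of class $C^2$, and constant on each wall. It satisfies

$$|\tilde\psi|\lesssim h^2,\quad|\nabla\tilde\psi|\le h^{5/4},\quad|\nabla^2\psi|\lesssim h^{-5/4},\quad|\bar\psi''|\le3,\quad|\bar\psi'-(b^2-y^2)|\le h^{1/4}\rho. \tag{7}$$

Let $\mathbf v=(\psi_y,-\psi_x)$ and $\mathcal L=\mathbf v\cdot\nabla-\nu\Delta$. If $\mathcal L\omega=0$, then the flux

$$\mathcal J[\omega]=\overline{\omega_y}+\nu^{-1}\overline{\psi_x\omega}$$

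is independent of $y$.

Let $\Theta$ be the unique solution of

$$\mathcal L\Theta=0,\qquad\Theta|_{y=\pm1}=\pm1 .$$

It is symmetric, belongs to $W^{3,p}$ for all finite $p$, and satisfies $|\Theta|\le1$. Set

$$\theta=\Theta-y,\qquad r=\mathbf v\cdot\nabla\Theta=\nu\Delta\theta,\qquad\mathrm{Nu}=\mathcal J[\Theta].$$

Averaging $\mathcal J[\Theta]$ in $y$ gives

$$\frac1{2L}\int_\Omega\psi_x\Theta=\nu(\mathrm{Nu}-1). \tag{8}$$

### 3.1 Estimates outside the critical layers

Where $\rho\ge h$, the derivative $\psi_y$ has the sign of $b^2-y^2$, and $|\psi_y|\asymp\rho$. Fix a large constant $R_0$. For $\eta\in[-1,1]$ with $\rho(\eta)\ge R_0h$, the equation

$$\psi(x,\mathsf y)=\bar\psi(\eta),\qquad|\mathsf y-\eta|\le\rho(\eta)/2,$$

has a unique solution $\mathsf y(x,\eta)\in[-1,1]$. Near the walls this uses $\tilde\psi(x,\pm1)=0$. By (7), and since $\mathsf y_x=-\psi_x/\psi_y$ and $\mathsf y_\eta=\bar\psi'(\eta)/\psi_y$,

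$$|\mathsf y-\eta|\lesssim\frac{h^2}\rho,\qquad|\mathsf y_x|+|\mathsf y_\eta-1|\lesssim e:=\frac{h^2}{\rho^2}+\frac{h^{5/4}}\rho. \tag{9}$$

Thus $(x,\eta)$ are coordinates with Jacobian $\asymp1$ on a region containing $\{\rho(y)\ge2R_0h\}$. For $R\ge R_0$,

$$\int_{\rho\ge Rh}e\lesssim\frac hR+h^{5/4}|\log h|,\qquad\int_{\rho\ge Rh}e^2\lesssim\frac h{R^3}+h^{3/2}. \tag{10}$$

Consider any streamline that is a periodic graph $y=\mathsf y(x)$ with $\psi_y\ne0$ on it. Then

$$\frac d{dx}\Theta(x,\mathsf y)=\frac r{\psi_y},\qquad\overline{(\Theta_y-\mathsf y_x\Theta_x)(x,\mathsf y)}=\mathrm{Nu}. \tag{11}$$

The second identity follows by integrating $\mathcal L\Theta=0$ between the streamline and the upper wall.

The first two bounds below use devices familiar from the theory of strong advection [4, 17].

**Lemma 3.** We have

$$\|\nabla\theta\|_2\lesssim h^{1/2},\qquad\|r\|_2\lesssim h^{21/8},\qquad\|\Theta_x\|_{L^{4/3}(y>1-3d)}\lesssim h^2,\qquad\mathrm{Nu}=1+O(h).$$

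*Proof.* We construct a Lipschitz function $G$ that is constant on streamlines. Put $G=\eta$ where $\rho(\eta)\ge2R_0h$. Put $G=\pm b$ in the two bands not covered by the coordinates. In between, let $G$ be affine in $\eta$. Then $G=\pm1$ on the walls, and $\|\nabla(G-y)\|_2^2\lesssim h$ by (9) and (10).

Test $\mathcal L\Theta=0$ with $\Theta-G\in H^1_0$. The advection term vanishes because $\mathbf v\cdot\nabla G=0$. Hence $\int\nabla\theta\cdot\nabla(\theta-(G-y))=0$, which gives the first bound. Testing with $\Theta$ gives $2L\,\mathrm{Nu}=2L+\|\nabla\theta\|_2^2$, which gives the last.

Since $r=0$ on the walls and $\nabla\cdot\mathbf v=0$,

$$\|r\|_2^2=-\nu\int\nabla\Theta\cdot\nabla r=-\nu\sum_{i,j}\int\partial_i\Theta\,\partial_iv_j\,\partial_j\Theta .$$

Insert $\nabla\Theta=\mathbf e_2+\nabla\theta$ and use $\int\partial_yv_2=0$. This gives $\|r\|_2^2\lesssim h^6h^{-5/4}h^{1/2}=h^{21/4}$.

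For $y>1-3d$ we have $|\psi_y|\gtrsim1$ and $\Theta_x=(\psi_x+\psi_x\theta_y+r)/\psi_y$. Here $\|\psi_x\|_2\lesssim h^2$, and

$$\|\psi_x\theta_y\|_{4/3}\le\|\psi_x\|_2^{1/2}\|\psi_x\|_\infty^{1/2}\|\theta_y\|_2\lesssim h^{17/8}.$$

The third bound follows. ∎

Put $W(x,\eta)=\Theta(x,\mathsf y(x,\eta))$ and $f(\eta)=\overline W$. Then $f(1)=1$, and $f(0)=0$ by symmetry.

**Lemma 4.** On $\{\rho\ge2R_0h\}$ write $\Theta=f(y)+h^2\big(\frac{\varphi}{b^2-y^2}+\mathcal E\big)$. For $R\ge2R_0$,

$$\int_{\rho\ge Rh}\|\mathcal E\|_{L^2_x}\,dy\lesssim R^{-1/2}+h^{1/4}|\log h|, \tag{12}$$

$$\int_{\rho\ge Rh}|f'-\mathrm{Nu}|\,d\eta\lesssim h\big(R^{-1}+h^{1/4}|\log h|\big). \tag{13}$$

Moreover,

$$\|\tilde\Theta\|_2\lesssim h^{3/2},\qquad\sup_{\rho(y)\le2R_0h}\|\tilde\Theta(\cdot,y)\|_{L^2_x}\lesssim h. \tag{14}$$

*Proof.* With $\eta=\eta(x,y)$, decompose

$$\Theta-f(y)=(W-f)(x,\eta)+\int_y^\eta(f'-1)+(\eta-y).$$

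For the first term, (11) and Poincaré's inequality in $x$ give $\|\rho(W-f)\|_2\lesssim\|r\|_2\lesssim h^{21/8}$.

For the second, $f'-1=\overline{\theta_y\mathsf y_\eta+\mathsf y_\eta-1}$ has $L^2$ norm $O(h^{1/2})$. The term is bounded by $Ch^2/\rho$ times the Hardy–Littlewood maximal function of $f'-1$, extended by zero. Its product with $\rho$ is therefore $O(h^{5/2})$ in $L^2$.

For the third, Taylor expansion of $\bar\psi(\eta)-\bar\psi(y)=h^2\varphi$ and (7) give

$$\eta-y=\frac{h^2\varphi}{b^2-y^2}+O\Big(\frac{h^4}{\rho^3}\Big)+O\Big(\frac{h^{9/4}}\rho\Big).$$

Altogether $\mathcal E=\mathcal E_1+\mathcal E_2$, with $\|\rho\mathcal E_1\|_2\lesssim h^{1/2}$ and $|\mathcal E_2|\lesssim h^{1/4}/\rho$. This proves (12), and also $\|\tilde\Theta\|_{L^2(\rho\ge2R_0h)}\lesssim h^{3/2}$.

In particular, near each of $\pm b$ there is a level with $2R_0h\le\rho\le3R_0h$ on which $\|\tilde\Theta\|_{L^2_x}\lesssim h$. Integrating $\tilde\theta_y$ from that level gives (14).

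Finally, (11) gives $f'-\mathrm{Nu}=\overline{(1+\theta_y)(\mathsf y_\eta-1)+\mathsf y_x\theta_x}$. The left side of (13) is thus at most $C(\|e\|_1+h^{1/2}\|e\|_2)$, with norms taken over $\rho\ge Rh$. Now apply (10). ∎

### 3.2 The nonlinear critical layer

Call a sequence of admissible triples *convergent* if $h\to0$, $b\to b_0$, and $\varphi\to\varphi_0$ uniformly. Every sequence with $h\to0$ has a convergent subsequence. For a convergent sequence put

$$A(x)=\frac{\varphi_0(x,b_0)}{b_0},\qquad\zeta_h(x,Y)=\frac{\Theta(x,b+hY)-\bar\Theta(b)}h .$$

The next lemma is a Prandtl–Batchelor principle [2] that requires only continuity of $A$.

**Lemma 5.** Along a convergent sequence, $\zeta_h\rightharpoonup\zeta_A$ in $L^2_{\rm loc}$. For each large fixed $R$,

$$h^{-1}\big(f(b+Rh)-f(b-Rh)\big)\to2F_A(R). \tag{15}$$

*Proof.* It suffices to prove this along a subsequence of any given subsequence. By Lemma 3 and (14), we may assume that $\zeta_h\rightharpoonup\zeta$ in $L^2_xH^1_Y$ on bounded sets. Note that $\bar\zeta(0)=0$.

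Set $\Psi_h=(\bar\psi(b)-\psi(x,b+hY))/(bh^2)$. By (7), locally uniformly,

$$\Psi_h\to Y^2-A(x),\qquad\partial_Y\Psi_h\to2Y .$$

By Lemma 3,

$$B_h:=\partial_Y\Psi_h\,\partial_x\zeta_h-\partial_x\Psi_h\,\partial_Y\zeta_h=-\frac r{bh^2},\qquad\|B_h\|_{L^2(dx\,dY)}\lesssim h^{1/8}. \tag{16}$$

*Step 1: open streamlines.* Let $J$ be a compact interval in $\{|N|>N_A\}$. Constants in this step may depend on $J$. For $N\in J$ and small $h$, the equation $\Psi_h(x,Y)=\overline{\Psi_h}(N)$ defines a graph $Y=\mathsf Y_h(x,N)$. Uniformly,

$$\mathsf Y_h\to\mathsf Y:=\operatorname{sgn}(N)\sqrt{N^2+A},\qquad\partial_N\mathsf Y_h\to N/\mathsf Y .$$

For large $|N|$, this is the streamline $\eta=b+hN$ of §3.1.

Put $W_h(x,N)=\zeta_h(x,\mathsf Y_h)$ and $F_h=\overline{W_h}$. Both $W_h$ and $\partial_NW_h$ are bounded in $L^2$. After a diagonal extraction, $F_h\to F$ uniformly on every such $J$. Since $\partial_xW_h=B_h/\partial_Y\Psi_h$,

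$$\big\|\sup_x|W_h-F_h|\big\|_{L^2(J)}\to0. \tag{17}$$

Hence $W_h\to F$ and $\partial_NW_h\rightharpoonup F'$ in $L^2$. It follows that $\zeta(x,\mathsf Y(x,N))=F(N)$.

The flux identity in (11) reads

$$\overline{\partial_NW_h/\partial_N\mathsf Y_h}=\mathrm{Nu}+\overline{\mathsf y_x\Theta_x},\qquad \mathsf y=b+h\mathsf Y_h .$$

On these streamlines $|\mathsf y_x|\lesssim h^{1/4}$, while $\Theta_x$ is bounded in $L^2(dx\,dN)$. Passing to the limit gives

$$F'(N)=|N|\Big/\overline{\sqrt{N^2+A}}\qquad(|N|>N_A). \tag{18}$$

*Step 2: there is no jump across the eye.* For $g\in C_c^\infty(-\infty,N_A^2)$ put

$$I_h(x)=\int_{-R}^Rg(\Psi_h)\,\partial_Y\Psi_h\,\zeta_h\,dY,$$

with $R$ so large that $g(\Psi_h)=0$ near $Y=\pm R$. We have $\partial_x(g(\Psi_h)\partial_Y\Psi_h)=\partial_Y(g(\Psi_h)\partial_x\Psi_h)$. Integration by parts therefore gives $I_h'=\int g(\Psi_h)B_h\,dY$.

At a minimum point $x_0$ of $A$, the limit of $\Psi_h$ is $Y^2+N_A^2$. So $I_h(x_0)=0$ for small $h$. By (16), $I_h\to0$ uniformly, and thus

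$$\int g(Y^2-A(x))\,Y\zeta(x,Y)\,dY=0\quad\text{for a.e. }x .$$

Taking a countable dense family of $g$, we find that for almost every $x$ the function $\zeta(x,\cdot)$ is even on $\{Y^2<N_A^2+A(x)\}$. It is also continuous in $Y$. Hence the one-sided limits of $F$ at $N_A$ and at $-N_A$ have a common value $F_0$.

*Step 3: the limit is constant in the eye.* Fix $\sigma>0$. By (17), there are $N_h^\pm\in\pm[N_A+\sigma,N_A+2\sigma]$ such that $\sup_x|W_h(x,N_h^\pm)-F(N_h^\pm)|\to0$. The eye lies between these two streamlines. Apply the maximum principle for $\mathcal L$ between them, let $h\to0$, and then let $\sigma\to0$. We obtain $\zeta=F_0$ in the eye.

With (18), this gives $\zeta=F_0+\zeta_A$. Since $\bar\zeta(0)=0$, we have $F_0=0$. Finally, the left side of (15) is $F_h(R)-F_h(-R)$. ∎

### 3.3 The induced outer flow

Define

$$\varphi^I=-2h^{-2}\Delta^{-1}\tilde\Theta .$$

We use the following bound for the explicit Dirichlet Green function of $\partial_y^2-k^2$, $k\neq0$:

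$$|k\,\mathsf G_k(y,y')|+|\partial_y\mathsf G_k(y,y')|\lesssim e^{-|k||y-y'|}. \tag{19}$$

**Proposition 6.**

(a) $\|\varphi^I-K_b\varphi\|_X\to0$ as $h\to0$, uniformly over admissible triples.

(b) $\|\nabla\varphi^I\|_\infty\lesssim h^{-5/8}$ and $\|\varphi^I_{xy}\|_{\rm wall}\lesssim1$.

(c) Along a convergent sequence,

$$\frac{\mathrm{Nu}-1}h\to2\ell[A],\qquad\frac{\bar\theta}h\to2\ell[A]\,(y-\mathbf 1_{y>b_0})\quad\text{in }L^1(0,1).$$

*Proof.* (a) It suffices to consider a convergent sequence. By (12) and (14),

$$-2h^{-2}\tilde\Theta-\mathbf 1_{\rho\ge2R_0h}\frac{2\varphi}{y^2-b^2}$$

is bounded in $L^1_yL^2_x\subset\mathcal H^{-5/8}$. By (2), $\Xi_h:=-2h^{-2}\tilde\Theta-V_b\varphi$ is then bounded in $\mathcal H^{-5/8}$.

Let $\xi$ be a Dirichlet eigenfunction and let $R$ be large. By Lemma 5,

$$h^{-2}\int_{|y-b|<Rh}\tilde\Theta\,\xi\ \to\ \iint_{|Y|<R}\widetilde{\zeta_A}(x,Y)\,\xi(x,b_0)\,dx\,dY=0,$$

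because $\zeta_A$ is odd in $Y$. The same holds at $-b$ by symmetry. Now (2) and (12) give $\limsup|\langle\Xi_h,\xi\rangle|\le C_\xi R^{-1/2}$. Thus $\Xi_h\rightharpoonup0$ in $\mathcal H^{-5/8}$, and by compactness $\Xi_h\to0$ in $\mathcal H^{-3/4}$. Applying $\Delta^{-1}$ proves (a).

(b) By (14) and Lemma 3, $\|\varphi^I\|_{H^2}\lesssim h^{-1/2}$ and $\|\varphi^I\|_{H^3}\lesssim h^{-3/2}$. Hence $\|\nabla\varphi^I\|_\infty\lesssim\|\varphi^I\|_{H^{17/8}}\lesssim h^{-5/8}$.

Let $\chi_1(y)$ be smooth, equal to $1$ for $y\ge1-2d$ and to $0$ for $y\le1-3d$. Then

$$\Delta(\chi_1\varphi^I_x)=H+2\chi_1'\varphi^I_{xy}+\chi_1''\varphi^I_x,\qquad H=-2h^{-2}\chi_1\Theta_x .$$

Here $\|H\|_{4/3}\lesssim1$ by Lemma 3, and $\|\varphi^I\|_{H^1}\lesssim1$ by (a). By (19),

$$\|(\varphi^I_{xy})_k\|_{L^\infty(1-d,1)}\lesssim|k|^{-1/4}\|H_k\|_{L^{4/3}}+|k|e^{-|k|d}.$$

By Minkowski's inequality, the $\ell^2$ norm of the first term is at most $C\|H\|_{L^{4/3}_yH_x^{-1/4}}$. This is $O(1)$, since $L^{4/3}\subset H^{-1/4}$ on the circle.

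(c) Use $f(1)-f(0)=1$, (13) and (15):

$$1=\mathrm{Nu}\,(1-2Rh)+2hF_A(R)+O(h/R)+o(h).$$

Let $h\to0$ and then $R\to\infty$ to get the first limit.

On $[0,1]\cap\{\rho\ge Rh\}$, (13) gives

$$f(y)-y=(\mathrm{Nu}-1)(y-\mathbf 1_{y>b})+O(h/R)+o(h).$$

On the same set, $\bar\Theta-f=O(h^2)$ in $L^1$ by (12). On $\{\rho<Rh\}$ use $\|\bar\theta\|_\infty\lesssim h^{1/2}$, which follows from Lemma 3. This gives the second limit. ∎

## 4. The wall layers

We now correct $-2\Theta$ so that the induced wave satisfies the no-slip condition exactly. Near the upper wall put $y=1-\varepsilon Z$, and let

$$c=-\bar\psi'(1)=1-b^2+O(h^{1/4}).$$

On functions of $(x,Z)$,

$$\mathcal L=\mathcal L_0+p\,\partial_x+q\,\partial_Z,\qquad\mathcal L_0=-c\,\partial_x-\partial_Z^2-\varepsilon^2\partial_x^2,\qquad p=\psi_y+c,\quad q=\psi_x/\varepsilon .$$

On the mode $k\ne0$ we have $\mathcal L_0=-\partial_Z^2+\sigma_k^2$, where $\sigma_k^2=-ick+\varepsilon^2k^2$ and $|\arg\sigma_k|\le\pi/4$. Put $s_k=(|k|+\varepsilon^2k^2)^{1/2}\asymp|\sigma_k|$, and $s_0=1$.

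Fix $\kappa>0$, independent of $h$ and of the triple, with $\operatorname{Re}\sigma_k\ge2\kappa$ for all $k\ne0$. Write

$$|F|_\kappa=\int_0^\infty e^{\kappa Z}|F|\,dZ,\qquad n_k(w)=s_k^2|w_k|_\kappa+s_k|w_k'|_\kappa+|w_k''|_\kappa .$$

Define spaces of real functions by the norms

$$\|w\|_{\mathcal W}^2=\sum_kn_k(w)^2,\qquad\|F\|_{\mathcal F}^2=\sum_k|F_k|_\kappa^2,\qquad\|g\|_{\mathcal G}^2=\sum_{k\ne0}s_k^4|g_k|^2,$$

where $g=g(x)$ has mean zero. We record that

$$\sum_ks_k^{-2}\lesssim|\log h|,\qquad s_k\|e^{\kappa Z}w_k\|_\infty+\|e^{\kappa Z}w_k'\|_\infty\le n_k(w). \tag{20}$$

Fix $\chi\in C_c^\infty[0,d)$ with $\chi=1$ on $[0,d/2]$. Let $\mathcal Bw$ be the symmetric function on $\Omega$ that equals $\varepsilon^{-1}\chi(\varepsilon Z)w(x,Z)$ for $y>0$.

For symmetric $\omega$, define its *slip* by $\Gamma\omega=\partial_y\Delta^{-1}\tilde\omega|_{y=1}$. Green's formula gives $(\Gamma\omega)_k=\int_0^1\omega_k\tau_k\,dy$. Here $\tau_k=\cosh ky/\cosh k$ if $k/\alpha$ is odd, and $\tau_k=\sinh ky/\sinh k$ if it is even.

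Uniformly in $k\ne0$, we have $\chi(z)\tau_k(1-z)=e^{-|k|z}+O(z)$. Hence

$$D_k:=\int_0^\infty e^{-\sigma_kZ}\chi(\varepsilon Z)\tau_k(1-\varepsilon Z)\,dZ=\frac1{\sigma_k+\varepsilon|k|}+O(\varepsilon s_k^{-2}),\qquad|D_k|\asymp s_k^{-1}. \tag{21}$$

Let $g=2h^{-2}\Gamma\Theta=-\varphi^I_y(\cdot,1)$. Define $w^0$ by $w^0_0=0$ and $w^0_k=g_kD_k^{-1}e^{-\sigma_kZ}$ for $k\ne0$.

**Proposition 7.** There are $w\in\mathcal W$ and a symmetric corrector $\mathcal Cw$, with $\|\mathcal Cw\|_{H^2}=O(h^\infty)$, such that

$$\omega^\sharp=-2\Theta+h^2(\mathcal Bw+\mathcal Cw)\in H^1(\Omega)$$

satisfies $\mathcal L\omega^\sharp=0$ and $\Gamma\omega^\sharp=0$. Moreover, $\|w\|_{\mathcal W}\lesssim1$ and $\|w-w^0\|_{\mathcal W}\lesssim h^{3/2}$.

*Proof.* *The model problem.* We claim that $w\mapsto(\mathcal L_0w,\Gamma\mathcal Bw)$ is an isomorphism $\mathcal W\to\mathcal F\times\mathcal G$ with uniformly bounded inverse. For $k=0$, integrate twice from infinity. For $k\ne0$, the particular solution

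$$w_k^{\rm p}=\frac1{2\sigma_k}\int_0^\infty e^{-\sigma_k|Z-Z'|}F_k(Z')\,dZ'$$

has $n_k(w^{\rm p})\lesssim|F_k|_\kappa$ by Young's inequality. Its slip is $O(s_k^{-2}|F_k|_\kappa)$. The homogeneous solution $D_k^{-1}e^{-\sigma_kZ}$ has slip $1$ and $n_k\lesssim s_k^2$. Adding the appropriate multiple of it proves the claim.

*The perturbation.* Let $Z_0=h^{-1/8}$ and $\mathcal Pw=\mathbf 1_{Z<Z_0}(pw_x+qw_Z)$. The last bound in (6), and $\psi_x=0$ on the wall, give

$$\sum_k\|p_k\|_{L^\infty(0,Z_0)}\lesssim\varepsilon Z_0+h^{7/4},\qquad\Big(\sum_k\|q_k\|^2_{L^\infty(0,Z_0)}\Big)^{1/2}\le Z_0h^{7/4}.$$

Also $\|w_x\|_{\mathcal F}\le\|w\|_{\mathcal W}$, and $\sum_k|w_k'|_\kappa\lesssim|\log h|^{1/2}\|w\|_{\mathcal W}$ by (20). Since $\ell^1*\ell^2\subset\ell^2$, we get $\|\mathcal P\|_{\mathcal W\to\mathcal F}\lesssim h^{3/2}$.

*The corrector.* Let $\mathcal Rw$ be the symmetric function that for $y>0$ equals

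$$\varepsilon^{-1}\big(\chi(\varepsilon Z)\mathbf 1_{Z\ge Z_0}(pw_x+qw_Z)+[\mathcal L,\chi(\varepsilon Z)]w\big).$$

If $(\mathcal L_0+\mathcal P)w=0$, then $\mathcal L\mathcal Bw=\mathcal Rw$. The function $\mathcal Rw$ is supported in $Z\ge Z_0$. It involves only $w$, $w_x$ and $w_Z$, with coefficients bounded by powers of $h^{-1}$. By (20) and $\varepsilon|k|\le s_k$, we have $\mathcal Bw\in H^1$ and $\|\mathcal Rw\|_2=O(h^\infty)\|w\|_{\mathcal W}$.

Let $\mathcal Cw\in H^2\cap H^1_0$ solve $\mathcal L\mathcal Cw=-\mathcal Rw$. The energy estimate and elliptic regularity give

$$\|\Gamma\mathcal Cw\|_{\mathcal G}\lesssim\|\mathcal Cw\|_{H^2}\lesssim\nu^{-2}\|\mathcal Rw\|_2=O(h^\infty)\|w\|_{\mathcal W}.$$

*The datum.* By Proposition 6(b) and Lemma 3,

$$\|g\|_{\mathcal G}\lesssim\|\varphi^I_{xy}\|_{\rm wall}+h^{-2}\nu\|\Theta_{xx}\|_2\lesssim1+h^{-2}\|r\|_2\lesssim1 .$$

A Neumann series now solves $(\mathcal L_0+\mathcal P)w=0$, $\Gamma(\mathcal B+\mathcal C)w=g$ uniquely. Its first term is $w^0$, and the stated bounds follow. ∎

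Near $y=0$ we have $\mathcal Bw=0$. Evaluating the flux there gives $\mathcal J[\omega^\sharp]=-2\,\mathrm{Nu}+O(h^\infty)$. Define

$$\gamma=-\frac2{\mathcal J[\omega^\sharp]}=\frac1{\mathrm{Nu}}+O(h^\infty),\qquad\omega=\gamma\omega^\sharp,\qquad T=h^{-2}\Delta^{-1}\tilde\omega .$$

By construction and symmetry,

$$\mathcal L\omega=0,\qquad\mathcal J[\omega]=-2,\qquad T=T_y=0\ \text{ on both walls}. \tag{22}$$

With $\varphi^B=\Delta^{-1}\widetilde{\mathcal Bw}$,

$$T=\gamma(\varphi^I+\varphi^B)+O(h^\infty)\quad\text{in }H^4. \tag{23}$$

**Proposition 8.** Uniformly over admissible triples, $\|T-K_b\varphi\|_X\to0$, and

$$\|\nabla T\|_\infty\lesssim h^{-5/8},\qquad\|\nabla^2T\|_\infty\lesssim h^{-25/8},\qquad\|T_{xy}\|_{\rm wall}\lesssim1,\qquad\|\bar\omega+2y\|_\infty\lesssim h^{1/2}.$$

For fixed $h$, the map $(\varphi,m,b)\mapsto\omega$ is bounded and continuous from the admissible set, with the topology of $C^2\times C^0\times\mathbb R$, into $C^{1/4}(\bar\Omega)$.

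*Proof.* Any $\xi\in\mathcal H^{3/4}$ satisfies $|\xi_k(1-\varepsilon Z)|\lesssim(\varepsilon Z)^{1/4}\|\xi_k\|_{H^{3/4}}$, and likewise at the lower wall. Hence $\|\mathcal Bw\|_{\mathcal H^{-3/4}}\lesssim\varepsilon^{1/4}$, and so $\|\varphi^B\|_X\to0$. By (19),

$$\|\nabla\varphi^B\|_\infty\lesssim\sum_k|w_k|_\kappa\lesssim1,\qquad\|\varphi^B_{xy}\|_{\rm wall}\lesssim\|w_x\|_{\mathcal F}\lesssim1 .$$

With (23) and Proposition 6, this proves the convergence and the bounds on $\nabla T$ and $T_{xy}$.

By (20), $\|w\|_\infty\lesssim|\log h|^{1/2}$ and

$$\|w\|_{C^{1/4}}\lesssim\sum_kn_k(w)\big(|k|^{1/4}s_k^{-1}+s_k^{-3/4}\big)\lesssim\varepsilon^{-1}\|w\|_{\mathcal W}.$$

Also $\|\theta\|_{H^2}\lesssim\nu^{-1}\|r\|_2$. Therefore $\|\Delta T\|_\infty\lesssim h^{-3}|\log h|^{1/2}$, and $\|\Delta T\|_{C^{1/4}}\lesssim h^{-C}$ for a fixed $C$. The $L^p$ and Schauder estimates, with interpolation, give

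$$\|\nabla^2T\|_\infty\le C_p\|\Delta T\|_{L^p}^{1-t}\|\Delta T\|_{C^{1/4}}^t,\qquad t=\frac8{p+8}.$$

A large fixed $p$ gives the bound $h^{-25/8}$.

Since $w^0_0=0$, we have $\|\bar w\|_\infty\lesssim h^{3/2}$. The last bound then follows from

$$\bar\omega+2y=-2\gamma\bar\theta+2(1-\gamma)y+\gamma h^2\overline{\mathcal Bw}+O(h^\infty). \tag{24}$$

Now fix $h$. By elliptic theory, $\Theta\in H^2$ depends continuously on the triple, and hence so does $g\in\mathcal G$. The operators $\mathcal L_0$ and $\mathcal C$ depend continuously on it in norm. For $\mathcal P$, we need continuity of $(p_k)$ in $\ell^1L^\infty$ and of $(q_k)$ in $\ell^2L^\infty$. The first holds because each $p_k$ is continuous and (6) makes the tails uniformly small. The second holds because $\|q_k\|_\infty\le\varepsilon^{-1}\|(\psi_{xy})_k\|_{L^1}$. Thus $w\in\mathcal W$ and $\gamma$ are continuous, and so is $\omega\in C^{1/4}$. ∎

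## 5. The fixed point

Let $\mathcal A_h$ be the set of $(\varphi,m,b,a)$ with $(\varphi,m,b)$ admissible and $a\in[a_*/2,2a_*]$. It is a nonempty, closed, bounded, convex subset of $C^2\times C^0\times\mathbb R^2$. On $\mathcal A_h$ define

$$\mu_1=\pi_1(\varphi)-a,\qquad\mu_2=\pi_2(\varphi),\qquad\delta=T+\mu_1E_1+\mu_2E_2-\varphi,\qquad\mathcal M=\frac1{2L}\int_\Omega\psi_x\omega .$$

Let $\Pi$ and $\Pi'$ be the nearest-point projections onto $[b_*-\beta,b_*+\beta]$ and $[a_*/2,2a_*]$. Consider the map

$$(\varphi,m,b,a)\longmapsto\big(\varphi_+,\ \bar\omega+2y,\ \Pi(b-\mu_1),\ \Pi'(a-\mathcal M)\big),\qquad\varphi_+=\varphi+(I+\mathcal Q)\delta. \tag{25}$$

We check that it preserves $\mathcal A_h$. By Lemma 2,

$$\delta=-S_{b_*}(\varphi-a\Phi_1)+(T-K_{b_*}\varphi).$$

Consequently

$$\varphi_+-a\Phi_1=\big(I-(I+\mathcal Q)S_{b_*}\big)(\varphi-a\Phi_1)+(I+\mathcal Q)(T-K_{b_*}\varphi).$$

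By (4), (5) and Proposition 8, this has $X$ norm at most $\frac12+\frac14+o(1)$. So $\|\varphi_+\|_X\le M$.

On the other hand, $\varphi_+=T+\mu_1E_1+\mu_2E_2+\mathcal Q\delta$. The last three terms lie in a bounded subset of a fixed finite-dimensional space of smooth functions. Each bound in Proposition 8 improves the corresponding bound in (6) by a power of $h$. Hence (25) maps $\mathcal A_h$ into itself for small $h$.

By Proposition 8 and the Schauder estimate, the map is continuous, and its range is bounded in $C^{2,1/4}\times C^{1/4}\times\mathbb R^2$. Schauder's fixed point theorem gives a fixed point for every small $h$. Choose one. Since $I+\mathcal Q$ is invertible, it satisfies

$$\varphi=T+\mu_1E_1+\mu_2E_2,\qquad\bar\psi''=\bar\omega. \tag{26}$$

## 6. Proof of the theorem

We show that $\mu_1=\mu_2=0$ for small $h$, and then read off the asymptotics.

**Step 1: the wave speed.** By (26) and Proposition 8, $S_b\varphi=-aE_1+o(1)$ in $X$. So along any sequence $h\to0$ with $(a,b)\to(a_0,b_0)$,

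$$\varphi\to-a_0S_{b_0}^{-1}E_1\quad\text{in }X .$$

By Lemma 2, $\lim\mu_1$ has the sign of $b_0-b_*$.

Suppose that $\mu_1\ne0$ along a sequence $h\to0$. Since $b=\Pi(b-\mu_1)$, either $b=b_*+\beta$ and $\mu_1<0$, or $b=b_*-\beta$ and $\mu_1>0$. Both alternatives contradict the sign just found. Hence $\mu_1=0$ for all small $h$. It follows that

$$b\to b_*,\qquad c\to c_*,\qquad\|\varphi-a\Phi_1\|_X+\|\varphi^I-a\Phi_1\|_X\to0, \tag{27}$$

where the last term is handled by Proposition 6(a).

**Step 2: the amplitude.** We claim that along any sequence with $a\to a_0$,

$$h^{-7}\mathcal M\ \to\ a_0^2\,\phi'(1)^2\sqrt{\frac\alpha{8c_*}}-4\ell_0\sqrt{\frac{a_0}{b_*}}. \tag{28}$$

By (8),

$$\gamma^{-1}\mathcal M=-2\nu(\mathrm{Nu}-1)+\frac{h^4}{2L}\int_\Omega\varphi_x\,\mathcal Bw+O(h^\infty).$$

By (27) the sequence is convergent, with $A=(a_0/b_*)\cos\alpha x$. By Proposition 6(c), the first term produces the negative term in (28).

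For the integral, substitute (23) and (26) for $\varphi$. The supports of $E_2$ and $\mathcal Bw$ are disjoint. Every $u\in H^2\cap H_0^1$ satisfies

$$\int_\Omega u_x\Delta u=0, \tag{29}$$

so $\int\varphi^B_x\mathcal Bw=0$. Up to $O(h^\infty)$, only $\gamma\varphi^I$ contributes. By symmetry and Parseval's identity,

$$\frac1{2L\varepsilon}\int_\Omega\varphi^I_x\,\mathcal Bw=\sum_{k\ne0}ik\int_0^\infty\frac{\varphi_k^I(1-\varepsilon Z)}\varepsilon\,\chi(\varepsilon Z)\,w_{-k}(Z)\,dZ. \tag{30}$$

The $k$-th term is at most $C|k|^{-1}\|(\varphi^I_{xy})_k\|_{L^\infty(1-d,1)}\,n_k(w)$. So the sum over $|k|>K$ is $O(1/K)$, uniformly in $h$.

Fix $k$. By Lemma 3, $\varphi_k^I$ is bounded in $W^{2,4/3}(1-d,1)$. By (27) and compactness, it converges to $(a_0\Phi_1)_k$ in $C^1[1-d,1]$. Thus $g_k\to g_k^\infty$, where $g^\infty_{\pm\alpha}=-a_0\phi'(1)/2$ and all other $g_k^\infty$ vanish. Moreover, $\varepsilon^{-1}\varphi^I_k(1-\varepsilon Z)\chi(\varepsilon Z)$ is $O(Z)$ and tends to $g_k^\infty Z$.

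By (21) and Proposition 7,

$$w_k\to g_k^\infty\sigma_k^\infty e^{-\sigma_k^\infty Z}\ \text{ in }|\cdot|_\kappa,\qquad\sigma^\infty_k=\sqrt{c_*|k|}\,e^{-i\pi\operatorname{sgn}(k)/4}.$$

Hence (30) tends to

$$\frac{a_0^2\phi'(1)^2}4\sum_{k=\pm\alpha}\frac{ik}{\sigma^\infty_{-k}}=a_0^2\,\phi'(1)^2\sqrt{\frac\alpha{8c_*}} .$$

Since $h^4\varepsilon=\nu h=h^7$ and $\gamma\to1$, this proves (28).

By the definition of $a_*$, the limit in (28) has the sign of $a_0-a_*$. Since $a=\Pi'(a-\mathcal M)$, the endpoint argument of Step 1 shows that $\mathcal M=0$ for all small $h$. Then (28) forces $a\to a_*$.

**Step 3: the last multiplier.** By (26), $\tilde\omega=h^2\Delta(\varphi-\mu_2E_2)$. By (29),

$$0=2L\,\mathcal M=-h^4\mu_2\int_\Omega\varphi_x\Delta E_2 .$$

The integral tends to $-a_*\alpha\int\Phi_2\Delta E_2$, which is nonzero by (3). Hence $\mu_2=0$.

**Step 4: the Navier–Stokes solution.** We now have $\Delta\psi=\omega\in H^1$. By (22), $\mathcal L\omega=0$, and $\mathbf v=-c\,\mathbf e_1$ on both walls.

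The field $\mathbf v\cdot\nabla\mathbf v-\nu\Delta\mathbf v\in L^2$ is therefore curl free. The $x$-mean of its first component is $-\nu\mathcal J[\omega]=2\nu$. So the field equals $-\nabla P+2\nu\mathbf e_1$ with $P$ periodic.

Put $\mathbf u^\nu=\mathbf v+c\,\mathbf e_1$, $c^\nu=c$, $b^\nu=b$ and $\varphi^\nu=\varphi$. Then $\mathbf u^\nu(x-c^\nu t,y)$ solves (1). It is smooth by the regularity theory of the stationary Stokes system.

**Step 5: asymptotics.** Statement 1 follows from (27) and $a\to a_*$. Statement 4 follows from Lemma 5, since $\omega=-2\gamma\Theta+O(h^\infty)$ near $y=b$.

We have $\|\mathcal Bw\|_{L^1}\lesssim1$ and $(1-\gamma)/h\to2\ell_*$. So (24) and Proposition 6(c) give

$$m/h\to4\ell_*\mathbf 1_{y>b_*}\quad\text{in }L^1(0,1).$$

Since $U^\nu(y)-(1-y^2)=-\int_{|y|}^1m$ and $|\nabla\tilde\psi|\le h^{5/4}$, statement 2 follows.

Finally, both $\mathbf u^\nu$ and $\mathbf u_P$ satisfy the energy identity $\|\nabla\mathbf u\|_2^2=2\int u_1$. Subtracting, and using $-\Delta\mathbf u_P=2\mathbf e_1$, gives

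$$\|\nabla(\mathbf u^\nu-\mathbf u_P)\|_2^2=-2\int_\Omega(\mathbf u^\nu-\mathbf u_P)\cdot\mathbf e_1 .$$

Statement 3 now follows from statement 2 and $\int_{-1}^1\min(1-|y|,1-b_*)\,dy=c_*$. ∎

**Remark (fixed flow rate).** Steps 1–3 and the construction of the fixed point use only that $\gamma$ is continuous and equal to $1+O(h^{1/2})$. We may therefore take $\gamma=-\frac43\big/\int_{-1}^1y\,\overline{\omega^\sharp}\,dy$ instead. This gives waves satisfying statements 1 and 4 with exactly the laminar flow rate $4/3$, driven by a mean pressure gradient $2\nu(1+o(1))$.
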